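# Quantitative Helly and Steinitz theorems with the conjectured exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bárány, Katchalski and Pach conjectured in 1982 that if convex sets in $\mathbb R^d$ have an intersection of diameter $1$, then some $2d$ of them have an intersection of diameter $O(\sqrt d)$. The best known bound was $O(d^2)$. We prove the conjecture up to a polylogarithmic factor, and we obtain $O_\varepsilon(\sqrt d)$ with $(2+\varepsilon)d$ sets. The corresponding bounds hold for the quantitative Steinitz theorem. We also prove the volume version of Helly's theorem with $2d$ sets and the optimal ratio $(Cd)^{d/2}$.

## 1. Introduction

Bárány, Katchalski and Pach [BKP] asked how well an intersection of convex sets in $\mathbb R^d$ is approximated by the intersection of $2d$ of them. The cube shows that $2d$ cannot be lowered. The previous results are as follows.

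* **Diameter.** The conjectured ratio is $O(\sqrt d)$. Brazitikos [B1] obtained $O(d^{3/2})$ using $O(d)$ sets, and $O(\sqrt d)$ when every set is origin-symmetric. With $2d$ sets, Ivanov and Naszódi [IN1] obtained $O(d^3)$, and Almendra-Hernández, Ambrus and Kendall [AAK] obtained $O(d^2)$.
* **Steinitz's theorem.** If $\operatorname{conv}V$ contains the unit ball, the conjecture is that the hull of some $2d$ points of $V$ contains the concentric ball of radius $c/\sqrt d$. Ivanov and Naszódi [IN2] proved this with radius of order $d^{-2}$.
* **Volume.** With $2d$ sets, Naszódi [N] obtained the ratio $(Cd)^{2d}$ and Brazitikos [B2] obtained $(Cd)^{3d/2}$. Friedland [F] recently obtained $(Cd)^{d/2}$ using $O(d)$ sets.

Half-spaces tangent to a ball show that the orders $\sqrt d$ and $(cd)^{d/2}$ cannot be improved, even with $3d$ sets; see [B1, N, F, I].

Throughout, $C,c$ are positive absolute constants and $0<\varepsilon\le1$.

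**Theorem 1.** Let $V\subset\mathbb R^d$ satisfy $\operatorname{conv}V\supset B_2^d$. The convex hull of some at most $2d$ points of $V$ contains $d^{-1/2}(\log 3d)^{-C}B_2^d$. The convex hull of some at most $(2+\varepsilon)d$ points contains $c\varepsilon^3d^{-1/2}B_2^d$.

**Theorem 2.** Let $K$ be the intersection of finitely many closed convex sets in $\mathbb R^d$.

1. If $\operatorname{diam}K=1$, then some at most $2d$ of the sets have an intersection of diameter at most $\sqrt d\,(\log3d)^C$.
2. If $K$ is a convex body whose John ellipsoid is centred at $0$, then some at most $2d$ of the sets have an intersection contained in $d(\log3d)^CK$.

With $(2+\varepsilon)d$ sets, $(\log 3d)^C$ can be replaced by $C\varepsilon^{-3}$ in both statements.

**Theorem 3.** If the intersection $K$ in Theorem 2 is a convex body, then some at most $2d$ of the sets have an intersection of volume at most $(Cd)^{d/2}|K|$.

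We do not remove the logarithmic factor for exactly $2d$ sets, so the diameter conjecture in its exact form remains open. All three theorems follow from one linearly invariant statement.

**Theorem 4.** Let $\mu$ be a finitely supported probability measure on $\mathbb R^d$ with mean $0$, and put $h(x)=\int|\langle v,x\rangle|\,d\mu(v)$. There is $S\subset\operatorname{supp}\mu$ such that
$$h(x)\le\Lambda\max_{v\in S}\langle v,x\rangle\qquad(x\in\mathbb R^d),$$
in each of the following cases:

(a) $|S|\le2d$ and $\Lambda=(\log3d)^C$;

(b) $|S|\le(2+\varepsilon)d$ and $\Lambda=C\varepsilon^{-3}$.

Here is the idea. If $d+k$ weighted points dominate $h$, then $d$ further points balance them. Decreasing the excess $k$ increases the total weight polynomially, which is enough for (b). For (a), we show that if $2d$ points do not suffice, then the configuration is essentially a union of almost parallel classes. The accumulated weight can then be *reset*, at the price of multiplying $k$ by a fixed power of $\log d$. Alternating the two operations brings $k$ down to $0$.

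## 2. Tools

For a finite list $Y=(y_j)$ of vectors, write
$$h_Y(x)=\sum_j|\langle y_j,x\rangle|,\qquad \Sigma Y=\sum_jy_j,\qquad tY=(t_jy_j),\qquad Y[t]=\sum_jt_jy_j .$$
Sublists are written $Y_I$, and $\cup$ denotes concatenation. The function $h_Y$ is the support function of the zonotope $Z(Y)=\sum_j[-y_j,y_j]$. The letter $g$ denotes a standard Gaussian vector, and $\gamma_n$ its law.

Besides classical inequalities, we use three results.

**(T1)** (Reis–Rothvoss [RR].) For every list $Y$ in $\mathbb R^d$ there are weights $w\ge0$, at most $Cd$ of them nonzero, with $h_Y\le h_{wY}\le3h_Y$.

**(T2)** (Restricted invertibility; Spielman–Srivastava [SS], Youssef [Y].) Suppose that $\sum c_ju_j\otimes u_j$ is the identity of $\mathbb R^k$, where $c_j>0$ and $|u_j|=1$. For $0<\beta<1$, some $\lfloor(1-\beta)^2k\rfloor$ of the $u_j$ have a Gram matrix with all eigenvalues at least $\beta^2$.

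**(T3)** (Elton [E].) There is $c_0\in(0,1)$ with the following property. Let $Y\subset[-1,1]^n$ be compact, convex and symmetric, with $\mathbb E\max_{y\in Y}\langle g,y\rangle\ge n/20$. Then for some $\sigma$ with $|\sigma|\ge c_0n$, the coordinate projection of $Y$ on $\mathbb R^\sigma$ contains $[-c_0,c_0]^\sigma$. (This Gaussian form follows from the usual form with random signs by truncation and contraction.)

A *lift* of $Y=(y_j)$ over a list $E=(e_l)$ is a matrix $r$ with $y_j=\sum_lr_{lj}e_l$ for all $j$. Row norms are always Euclidean.

**Lemma 5.** If $h_Y\le\Gamma h_E$, then $Y$ has a lift over $E$ with row norms at most $\Gamma$.

*Proof.* For each sign vector $s$, choose $\xi(s)$ with $\|\xi(s)\|_\infty\le\Gamma$ and $E[\xi(s)]=Y[s]$. Put $r_{lj}=\mathbb E_s\,s_j\xi_l(s)$ and apply Bessel's inequality. ∎

The next lemma is a Sauer–Shelah type estimate, in the spirit of Szarek and Talagrand [ST].

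**Lemma 6.** Let $Y\subset\mathbb R^n$ be compact, convex and symmetric, with $\gamma_n(Y)\ge2^{-s}$ for an integer $1\le s\le n$. Put $\eta=s/(12n)$. For some $\sigma$ with $|\sigma|\ge n-s$, the projection of $Y$ on $\mathbb R^\sigma$ contains $[-\eta,\eta]^\sigma$.

*Proof.* For a convex set $W$ and a coordinate vector $e$, put $W^-=\{y:y\pm\eta e\in W\}$ and $W^+=W+\mathbb Re$. Integrating along lines gives $\gamma_n(W)\le\gamma_n(W^-)+\eta\gamma_n(W^+)$.

Apply this to each coordinate in turn, starting from $Y$. Index the resulting sets by the set $\sigma$ of coordinates at which $W^-$ was taken. If such a set is nonempty, the projection of $Y$ on $\mathbb R^\sigma$ contains a translate of $[-\eta,\eta]^\sigma$, and by symmetry it contains that cube. So if the lemma failed, then
$$\gamma_n(Y)\le\sum_{j>s}\binom nj\eta^j\le\sum_{j>s}4^{-j}<2^{-s}.\qquad∎$$

A polyhedron $\mathcal P\subset\mathbb R^n$ has *depth at most $s$* if $0\in\mathcal P$ and, at every point of $\mathcal P\cap[-1,1]^n$, the tight constraints of $\mathcal P$ (equations included) have rank at most $s$. The next lemma uses the walk of Lovett and Meka [LM].

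**Lemma 7.** Let $\mathcal P$ have depth at most $s$.

1. For each integer $q\ge1$ there is a random $\theta\in\mathcal P\cap[-1,1]^n$ whose expected number of coordinates in $(-1,1)$ is at most $2s+2^{-q}n$, and such that $\mathbb E\phi(\theta)\le\sqrt{2q}\,\mathbb E\phi(g)$ for every seminorm $\phi$.
2. If $n\ge8s$, then $\mathbb E\max\{\langle g,y\rangle:y\in\mathcal P\cap[-1,1]^n\}\ge n/4$.

*Proof.* Let $B_t$ be Brownian motion. Put $X_0=0$ and $dX_t=\Pi_t\,dB_t$, where $\Pi_t$ projects orthogonally onto the directions of the smallest face of $\mathcal P\cap[-1,1]^n$ containing $X_t$. This face changes at most $n$ times.

Let $f_t$ count the coordinates of $X_t$ in $(-1,1)$. It is nonincreasing, and $\operatorname{rank}\Pi_t\ge f_t-s$. Hence
$$2(\mathbb Ef_{t+2}-s)\le\mathbb E|X_{t+2}|^2-\mathbb E|X_t|^2\le\mathbb Ef_t .$$
This gives the count for $\theta=X_{2q}$. The seminorm bound holds because $X$ is the average of the Brownian motions $B$ and $2X-B$. Finally, $\mathbb E\langle B_4,X_4\rangle=\mathbb E|X_4|^2\ge n/2$ when $n\ge8s$, which proves part 2. ∎

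Put $L=\log d$. Whenever $L$ is used, $d$ is sufficiently large and all lists have at most $d^2$ entries. A list $(y_j)_{j\le n}$ is *$\delta$-thin over $E$* if
$$y_j=f_j+\sum_lr_{lj}e_l,$$
where the $f_j$ span a space of dimension at most $n/L^9$ and the rows of $r$ have norm at most $\delta$. The following is a constrained version of halving with Lewis weights, as in Talagrand [T].

**Lemma 8.** Suppose we are given at most three lists of length $n$, each $\delta$-thin over $E$, and a polyhedron $\mathcal P$ of depth at most $s$, where $s\ge1$. There are $G\subset[n]$ with $|G|\ge n/2$ and $\theta\in\mathcal P\cap[-1,1]^n$ supported on $G$ such that $\theta_j=\pm1$ for all but $Cs$ indices $j\in G$, and each of the lists $Y$ satisfies
$$|h_{(1+\theta)Y}-h_Y|\le L^{-3}h_Y+CL\delta\,h_E .$$

*Proof.* Fix one list and put $\alpha=6/L^9$. Minimize
$$\log\det\Big(\sum_j f_j\otimes f_j/\tau_j\Big)+\sum_j\tau_j$$
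over $\tau_j\ge\alpha$, taking the determinant on the span of the $f_j$. Let $\Pi$ be the orthogonal projection of $\mathbb R^n$ onto $\{(\langle f_j,x\rangle/\sqrt{\tau_j})_j:x\in\mathbb R^d\}$. At the minimum, $\Pi_{jj}\le\tau_j$, with equality if $\tau_j>\alpha$. So $\tau_j=\alpha$ for all but $n/6$ indices. Let $G$ be the set where this holds for every list.

For Gaussian $g\in\mathbb R^G$, put $\zeta_j=\sqrt{\alpha/\tau_j}\,(\Pi g)_j$. Then $\sum\zeta_jf_j=\sum g_jf_j$, each $\zeta_j$ has variance at most $\alpha$, and $g\mapsto\zeta$ is a contraction. Consequently
$$Y[g]=Y[\zeta]+\sum_l\langle r_l,g-\zeta\rangle e_l ,$$
where $r_l$ is row $l$ of $r$. With $N=\sqrt\alpha\,h_Y+\delta h_E$, this gives $\mathbb E\sup_{N(x)\le1}\langle Y[g],x\rangle\le C\sqrt L$. By the Sudakov–Fernique inequality, the seminorm
$$\phi(\theta)=\sup_{N(x)\le1}\Big|\sum_{j\in G}\theta_j|\langle y_j,x\rangle|\Big|$$
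satisfies $\mathbb E\phi(g)\le C\sqrt L$. Apply Lemma 7 in $\mathbb R^G$ with $q=\lceil\log_2(2n)\rceil$. By Markov's inequality, some outcome has at most $Cs$ fractional coordinates and $\phi(\theta)\le CL$ for every list. ∎

## 3. Families and their cost

Fix $\mu$ as in Theorem 4 and let $V=\operatorname{supp}\mu$. Passing to the span, we may assume that $h$ is a norm and that $0$ is interior to $Q=\operatorname{conv}V$. Let $\|\cdot\|$ be the Minkowski functional of $Q$.

A *family* is a list $A=(w_jv_j)$ with $w_j\ge0$ and $v_j\in V$. It *uses* the points $v_j$ with $w_j>0$. Entries using the same point may be merged. Its *mass* and *cost* are
$$m(A)=\sum_jw_j,\qquad c(A)=m(A)+\|-\Sigma A\|.$$
Cost is homogeneous and subadditive. By the triangle inequality, it does not increase when weights are decreased.

Given $u$, choose linearly independent $p_1,\dots,p_d\in V$ on one facet of $Q$ whose positive hull contains $-u$. Define a linear map $\lambda$ by $-y=\sum_i\lambda_i(y)p_i$. We call $\lambda$ a *frame* for $u$, and also for every other $y$ with $\lambda(y)\ge0$. For such $y$ we have $\sum_i\lambda_i(y)=\|-y\|$.

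If $\lambda$ is a frame for $\Sigma A$, the *completion* $\bar A=A\cup(\lambda_i(\Sigma A)p_i)_{i\le d}$ has sum zero and mass $c(A)$. If it uses the set $S$, then
$$h_A(x)\le h_{\bar A}(x)=2\sum_{a\in\bar A}\langle a,x\rangle_+\le2c(A)\max_{v\in S}\langle v,x\rangle. \tag{1}$$
In particular $Z(A)\subset2c(A)Q$. Hence, for families $A$ and $B$,
$$h_A\le\Gamma h_B\quad\Longrightarrow\quad c(A)\le m(A)+2\Gamma c(B). \tag{2}$$

Let $\kappa(k)$ be the least cost of a family $A$ of at most $d+k$ vectors with $h\le h_A$. By (1),
$$\text{the inequality of Theorem 4 holds with }|S|\le2d+k\text{ and }\Lambda=2\kappa(k). \tag{3}$$

Apply (T1) to the vectors $\mu(\{v\})(v,1)\in\mathbb R^{d+1}$. This gives a family $A_0$ of at most $C_1d$ vectors, with $C_1$ absolute, such that
$$h\le h_{A_0}\le3h,\qquad m(A_0)\le3 .$$
The family $(\mu(\{v\})v)$ has cost $1$. So $c(A_0)\le9$ by (2), and $\kappa(C_1d)\le9$.

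**Lemma 9.** For integers $0\le k'\le k$,
$$\kappa(k')\le C\Big(\frac{k+1}{k'+1}\Big)^2\sqrt{\log\frac{e(d+k)}{k'+1}}\;\kappa(k).$$

*Proof.* Deleting the vector whose coefficient in a linear dependence has largest modulus shows that $\kappa(j-1)\le2\kappa(j)$. We may therefore assume that $k'\ge10$. We may also assume that an optimal family $A$ for $\kappa(k)$ has exactly $d+k$ vectors.

The space $X=\{\theta:A[\theta]=0\}$ has dimension $k$. Give it the inner product defined by the John ellipsoid of $X\cap[-1,1]^{d+k}$, and let $\theta$ be standard Gaussian in $X$. Every coordinate has variance at most $1$. Put $\beta=k'/(5k)$. John's theorem and (T2) give a set $I$ with $k-k'/2\le|I|\le k$ such that the covariance of $\theta_I$ is at least $\beta^2\mathrm{Id}$.

Put $s=\lfloor k'/2\rfloor$ and $M=C\sqrt{\log(e(d+k)/k')}$. Šidák's inequality gives $\mathbb P(\|\theta\|_\infty\le M)\ge2^{-s}$. Let $Y$ be the projection of $X\cap[-M,M]^{d+k}$ on $\mathbb R^I$. By Anderson's inequality, $Y/\beta$ has standard Gaussian measure at least $2^{-s}$.

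Lemma 6 gives $\sigma$ with $|\sigma|\ge k-k'$ such that every point of $[-1,1]^\sigma$ extends to a vector of $X$ with sup norm at most $12kM/(\beta s)$. Therefore
$$h_{A_\sigma}\le \frac{12kM}{\beta s}\,h_{A_{\sigma^c}}.$$
Delete $A_\sigma$ and rescale. ∎

**Theorem 4(b)** follows from (3) and Lemma 9 with $k'=\lfloor\varepsilon d\rfloor$.

### Deduction of Theorems 1–3

*Theorem 1.* Write each point of $d^{-1/2}\{-1,1\}^d$ as the mean of a finitely supported probability measure on $V$. Let $\mu$ be the average of these measures. It has mean $0$, and $h(x)\ge c|x|/\sqrt d$ by the inequalities of Jensen and Khintchine. Apply Theorem 4.

*Theorem 2.* Write $K=\bigcap K_i$. For part 1, translate so that $0\in K\subset B_2^d$, and put $V=\bigcup K_i^\circ$. The closure of $\operatorname{conv}V$ is $K^\circ$, so $\operatorname{conv}V\supset\frac12B_2^d$. Apply Theorem 1, choose for each selected point a set $K_i$ whose polar contains it, and take polars.

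For part 2, put $K$ in John position. There are contact points $u_j$ and weights $c_j$ with $\sum c_ju_j=0$ and $\sum c_ju_j\otimes u_j=\mathrm{Id}$. The $u_j$ are extreme points of $K^\circ$, so they lie in $\bigcup K_i^\circ$. The measure $\mu=\frac1d\sum c_j\delta_{u_j}$ has $h(x)\ge|x|/d$. Theorem 4 gives a subfamily whose intersection lies in $\Lambda dB_2^d\subset\Lambda dK$.

*Theorem 3.* Use the same measure, and put $Z=\frac1d\sum c_j[-u_j,u_j]$. The volume formula for zonotopes and the Cauchy–Binet formula give
$$|Z|=(2/d)^d\sum_{|I|=d}|\det u_I|\prod_{j\in I}c_j\ \ge\ (2/d)^d\sum_{|I|=d}(\det u_I)^2\prod_{j\in I}c_j=(2/d)^d .$$
By Theorem 4(b), $cZ\subset\operatorname{conv}S_0$ for a set $S_0$ of at most $3d$ contact points.

For $S\subset S_0$, put $Q_S=\operatorname{conv}(S\cup\{0\})$. Applying Carathéodory's theorem to $y$ and $-y$ shows that every $y\in cZ$ lies in $Q_S\cap(-Q_S)$ for some $S$ with $|S|\le2d$. So one of these symmetric bodies, say $P$, has $|P|\ge8^{-d}|cZ|$. The intersection of the corresponding sets lies in $P^\circ$. By the Blaschke–Santaló inequality,
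$$|P^\circ|\le|B_2^d|^2(Cd)^d\le(Cd)^{d/2}|K|.\qquad∎$$

## 4. Structure when $2d$ points do not suffice

It remains to prove Theorem 4(a). Bounded dimensions are covered by Lemma 9, so let $d$ be large.

Call a quantity *moderate* if it is at most $L^a$ for an absolute constant $a$. Only finitely many such exponents occur below. Suppose, for a contradiction, that Theorem 4(a) fails with an exponent sufficiently large compared with all of them. By (1), we then have:

> **(H)** If $A$ has moderate cost and a completion $\bar A$ satisfies $h\le\Gamma h_{\bar A}$ with $\Gamma$ moderate, then $\bar A$ uses more than $2d$ points.

It is essential that **the constants in the counting bounds below do not depend on these exponents.**

For $k\ge1$, a *$k$-base* is a family $E$ of at most $d+k$ vectors, of moderate cost, such that $h\le\Gamma h_E$ for a moderate $\Gamma$. Multiplying its vectors by positive factors that are moderate and have moderate reciprocals gives another $k$-base. Hypothesis (H) immediately yields:

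> **(P)** If $E$ is a $k$-base and $\lambda$ is a frame for $\Sigma E$, then fewer than $k$ coordinates of $\lambda(\Sigma E)$ vanish.

From now on, fix $\varepsilon=c_0/100$.

**Lemma 10.** Let $E$ be a $k$-base and $\lambda$ a frame for $\Sigma E$. Let $G$ be a family of $|G|$ vectors and moderate cost. Let $\|\xi\|_\infty\le1/2$, and let $\Gamma\ge2$ be moderate.

(a) If $\lambda(E[\xi]+\Sigma G)\ge0$, then the set $I=\{l:\xi_l\le-1/\Gamma\}$ satisfies $(1-3\varepsilon)|I|\le|G|+Ck$.

(b) Suppose that $E[\xi]+\Sigma G=0$. Let $I^+\subset\{l:\xi_l\ge1/\Gamma\}$ and $\sigma\subset\{l:\xi_l\le0\}$, and suppose that $h_{E_\sigma}\le\Gamma(h_G+h_{E_{\sigma^c}})$. Then $(1-3\varepsilon)(|I^+|+|\sigma|)\le|G|+Ck$.

*Proof.* (a) Put $n=|I|$. We construct a completion that omits almost all of $E_I$.

*Step 1: making weights vanish.* Consider the polytope of vectors $b$ with
$$b_l=1\ \ (l\notin I),\qquad -\xi_l\le b_l\le1/\varepsilon\ \ (l\in I),\qquad\lambda(E[b])\ge0 .$$
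It contains $b=1$. Take a vertex $b$ minimizing $\sum_Ib_l$. At least $n$ inequalities are tight. At most $\varepsilon n$ of them are upper bounds, and by (P) fewer than $k$ involve $\lambda$. So $b+\xi$ vanishes on a set $I_1\subset I$ with $|I_1|\ge(1-\varepsilon)n-k$. Let $D$ be the family $(\lambda_i(E[b])p_i)$.

*Step 2: most of $E_{I_1}$ is redundant.* For $I'\subset I_1$ with $|I'|\ge16k$, put
$$Y=\{\zeta\in[-1,1]^{I'}:\ |\lambda_i(E[\zeta])|\le2\Gamma\lambda_i(E[b])\text{ for all }i\}.$$
Applying (P) to the weights $b\pm\zeta/(2\Gamma)$ shows that fewer than $2k$ indices $i$ are tight at any point of $Y$. By Lemma 7 and (T3), a projection of $Y$ contains $[-c_0,c_0]^\tau$ for some $\tau\subset I'$ with $|\tau|\ge c_0|I'|$. Since $E[\zeta]\in2\Gamma Z(D)$ for $\zeta\in Y$, we get
$$c_0h_{E_\tau}\le2\Gamma h_D+h_{E_{I'\setminus\tau}}.$$
Start with $I'=I_1$ and repeatedly remove $\tau$. After boundedly many steps we obtain $I_0\subset I_1$ with
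$$|I_0|\le\varepsilon n+16k,\qquad h_{E_{I_1}}\le C(\Gamma h_D+h_{E_{I_0}}). \tag{4}$$

*Step 3: restoring $I_0$.* Put $I_2=I_1\setminus I_0$. Consider the polytope of vectors $b'$ that equal $b$ off $I_2$ and satisfy
$$0\le b'_l\le b_l/\varepsilon\ \ (l\in I_2),\qquad|\lambda_i(E[b'-b])|\le(2/\varepsilon)\lambda_i(E[b])\ \ (i\le d).$$
Take a vertex minimizing $\sum_{I_2}b'_l/b_l$. At most $\varepsilon n$ upper bounds are tight. By (P) for the weights $b\pm\frac\varepsilon2(b'-b)$, fewer than $2k$ indices $i$ are tight. So $b'$ vanishes on all but $\varepsilon n+2k$ elements of $I_2$.

Put $w=b+\xi+\frac\varepsilon4b'\ge0$ and $A=wE\cup G$. The cost of $A$ is moderate, and $\lambda(\Sigma A)\ge\frac12\lambda(E[b])$. Also $w_l\ge\varepsilon/(4\Gamma)$ off $I_2$. By (4), $h$ is at most a moderate multiple of $h_{\bar A}$. But $w$ has at least $(1-3\varepsilon)n-Ck$ zeros, so $\bar A$ uses at most $2d+|G|+Ck-(1-3\varepsilon)n$ points. Now apply (H).

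(b) Put $n=|I^+|+|\sigma|$. Consider the vectors $b$ that equal $1$ off $I^+\cup\sigma$ and satisfy
$$b_l\ge-\xi_l/2\ \ (l\in I^+),\qquad b_l\ge-\xi_l\ \ (l\in\sigma),\qquad b\le1/\varepsilon,\qquad\lambda(E[b])\ge0 .$$
Take a vertex minimizing $\sum b_l$. At most $2\varepsilon n$ upper bounds are tight. Apply (a) to the vector $\varepsilon b/2$, with the empty family and with $4\Gamma/\varepsilon$ in place of $\Gamma$. It shows that at most $Ck$ lower bounds on $I^+$ are tight.

Thus at least $(1-2\varepsilon)n-Ck$ weights vanish in the completion of $(b+\xi)E\cup G$. Off $\sigma$ we have $b_l+\xi_l\ge1/(2\Gamma)$, so this completion dominates $h$ up to a moderate factor. Apply (H). ∎

Fix a threshold $\delta$. An entry of a matrix $r$ is *large* if $|r_{lj}|\ge\delta$. Row $l$ is a *hub* if
$$\sum_j\min(r_{lj}^2,\delta^2)\ge L^{10}\delta^2,$$
and *ordinary* otherwise. An ordinary row has at most $L^{10}$ large entries, and its remaining entries have norm at most $L^5\delta$.

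**Lemma 11.** Let $\Gamma$ and $1/\delta$ be moderate, and let $E$ be a $k$-base. Let $A=(a_j)_{j\le n}$ be a family with $m(A)\le\Gamma$ and $h_A\le\Gamma h_E$. Let $r$ be a lift of $A$ over $E$ with row norms at most $\Gamma$.

1. For $J\subset[n]$, at most $3|J|+Ck$ rows have norm at least $\delta$ on the columns $J$. If all $a_j$ are zero, the bound is $Ck$.
2. If $n\ge L^{13}k$, there are at most $Cn/L^{10}$ hubs.
3. If $n\ge L^{13}k$, at most $n/100$ columns have two large entries in ordinary rows.

*Proof.* We begin with a construction. Let $I$ be any set of rows having norm at least $\delta$ on $J$. Choose $\xi^0$ with $\|\xi^0\|_\infty\le\Gamma$ and $E[\xi^0]=-\Sigma A_J$. For Gaussian $g\in\mathbb R^J$, put
$$G=\Big(\frac{1+g_j/L}{4\Gamma}\,a_j\Big)_{j\in J},\qquad\xi=\frac{\xi^0-rg/L}{4\Gamma}.$$
Then $E[\xi]+\Sigma G=0$. With probability $1-o(1)$, all $|g_j|\le L/2$ and $\|\xi\|_\infty\le1/2$. For each $l\in I$, the probability that $|\xi_l|<\delta/(4\Gamma L^2)$ is at most $1/L$.

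Fix an outcome in which the first two bounds hold and all but $\varepsilon|I|$ rows of $I$ have $|\xi_l|\ge\delta/(4\Gamma L^2)$. Split those rows by the sign of $\xi_l$ into $I^+$ and $I^-$. Lemma 10, with $\sigma=\emptyset$ in (b), gives
$$|I^+|+|I^-|\ge(1-\varepsilon)|I|,\qquad(1-3\varepsilon)|I^\pm|\le|J|+Ck. \tag{5}$$

*Part 1* follows from (5). If all $a_j$ vanish, $G$ may be taken empty.

*Part 2.* Select each column independently with probability $4/L^{10}$. By Chebyshev's inequality, a given hub has norm at least $\delta$ on the selected columns with probability at least $1/2$. Take expectations in part 1.

*Part 3.* Suppose otherwise. For each offending column, designate two ordinary rows in which it is large. Select these columns independently with probability $1/(4L^{12})$. Keep a selected column if the other selected columns contribute at most $\delta^2/L^2$ to the sum of $\min(r_{lj}^2,\delta^2)$ over its two rows. By Markov's inequality, a selected column is kept with probability at least $1/2$.

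We obtain a set $J$ of $N\ge n/(800L^{12})$ columns, so $k=o(N)$. Their $2N$ designated rows are distinct. Restricted to $J$, each of these rows has one large entry, and its other entries have norm at most $\delta/L$.

Apply the construction to these $2N$ rows. By (5), $|I^\pm|\ge(1-6\varepsilon)N$. Choose $I'\subset I^-$ with $|I'|\ge N/3$ whose rows $l$ belong to distinct columns $j(l)$.

For signs $s\in\{-1,1\}^{I'}$, put $\theta_{j(l)}=s_l/(2r_{l,j(l)})$, and let all other coordinates of $\theta$ be zero. By Hoeffding's inequality, at least half of all sign choices satisfy
$$|(r\theta)_l-s_l/2|\le1/4\quad(l\in I'),\qquad\|r\theta\|_\infty\le L\Gamma/\delta .$$
Since $E[r\theta]=A[\theta]$, for these signs the restriction of $r\theta$ to $I'$ belongs to
$$Y=\{\zeta\in[-1,1]^{I'}:E[\zeta]\in\Gamma'Z(G\cup E_{(I')^c})\},$$
for a suitable moderate $\Gamma'$. Taking $s$ to be the signs of a new Gaussian vector shows that $Y$ satisfies the hypothesis of (T3).

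Hence there is $\sigma\subset I'$ with $|\sigma|\ge c_0N/3$ such that $h_{E_\sigma}$ is at most a moderate multiple of $h_G+h_{E_{\sigma^c}}$. Lemma 10(b) now gives
$$(1-3\varepsilon)(1-6\varepsilon+c_0/3)N\le N+o(N),$$
which contradicts $\varepsilon=c_0/100$. ∎

## 5. Resetting the cost

We continue to assume (H).

**Proposition 12.** If $1\le k\le C_1d$ and $\kappa(k)\le L^{110}$, then $\kappa(\lfloor L^{42}k\rfloor)\le L^{23}$.

Fix a family $E$ of at most $d+k$ vectors with $h\le h_E$ and $c(E)\le L^{110}$. Put $\delta=L^{-118}$.

### Step 1: assigning vectors to rows

We maintain a pool $P$, initially $A_0$, and a family $R$, initially empty. Throughout, $m(R\cup P)\le3$ and
$$h_{R\cup P}\le2h_{A_0}+L^8\delta h_E,\qquad h_{A_0}\le2h_{R\cup P}+L^8\delta h_E. \tag{6}$$
In particular, $h_{R\cup P}\le7h_E$.

While $P$ has $n\ge L^{13}k$ vectors, do the following. By Lemma 5, lift $P$ over $E$ with row norms at most $7$. Move to $R$ every vector $a_j$ that has a large entry, at threshold $\delta$, in an ordinary row. Record one such row $i(j)$ and its entry $\omega_j$.

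If at least $n/2$ vectors remain, they are $L^5\delta$-thin over $E$: take $f_j$ to be the contribution of the hubs and use Lemma 11(2). In that case apply Lemma 8 with two equations, namely $\sum\theta_j=0$ and preservation of mass. Replace the remaining pool $P$ by $(1+\theta)P$ and discard zero vectors.

Each stage reduces the size of $P$ by at least a tenth, so there are at most $CL$ stages. Each changes $h_{R\cup P}$ by at most $L^{-3}h_{R\cup P}+CL^6\delta h_E$. This proves (6) inductively.

Finally, for every $l$, add to $R$ the vector $\delta e_l$, with assigned row $l$ and $\omega=\delta$. By (2) and (6),
$$|P|<L^{13}k,\quad c(R\cup P)\le C,\quad h\le L^8h_{R\cup P},\quad\delta h_E\le h_R\le8h_E. \tag{7}$$
Every row is assigned at most $L^{12}$ vectors. For $a_j\in R$, write
$$a_j=\omega_je_{i(j)}+\rho_j,\qquad\delta\le|\omega_j|\le7 .$$
Deleting the recorded entries from the lifts gives a *reference lift* $r^0$ of $(\rho_j)$ over $E$. Its row norms are at most $L$, and $r^0_{i(j),j}=0$.

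In each row, choose as *representative* an assigned vector with largest $|\omega|$. Let $B$ be the family of representatives. Write $a_j^*=\omega_j^*e_{i(j)}+\rho_j^*$ for the representative of row $i(j)$, and put
$$\sigma_j=a_j-\frac{\omega_j}{\omega_j^*}a_j^*=\rho_j-\frac{\omega_j}{\omega^*_j}\rho_j^* .$$

### Step 2: replacing vectors by their representatives

**Lemma 13.** Let $J$ index vectors of $R$ assigned to distinct rows.

(i) There are a family $A'$ of at most $CL^{14}k$ vectors and a family $B'$ of multiples of representatives such that $c(A'\cup B')$ is moderate and
$$h_{R_J}\le4h_{A'\cup B'}+\delta^3h_E. \tag{8}$$

(ii) Suppose that a family $E^*$ contains $B$, has cost at most $C$, and is a $k^*$-base after merging entries, where $k^*\ge k$. Then (8) can be achieved with $|A'|\le CL^{14}k^*$ and $c(A'\cup B')\le CL^2$.

*Proof.* In case (i), put $k^*=k$. Write $a,a^*,\rho,\rho^*,\sigma$ and $e=(e_{i(j)})$ for the lists indexed by $J$. By (7), $h_\rho$ and $h_{\rho^*}$ are at most $15h_E$. We change weights $t\in\mathbb R_+^J$ in rounds, starting from $t=1$.

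*Constraints.* We keep $m(ta)$ and $m(ta^*)$ constant. We also fix a frame $\lambda$ for $\Sigma E+\Sigma e$ and require that
$$\lambda(\Sigma E+e[t])\ge0,\qquad m(te)+\sum_i\lambda_i(\Sigma E+e[t])\ \text{ stays constant}.$$
For every $t\ge0$ satisfying these constraints, $c(E\cup te)=c(E\cup e)\le2L^{110}$. So $E\cup te$ is a $k$-base after merging, and by (P) fewer than $k$ of the inequalities are tight.

In case (ii), we also impose the analogous constraints for $E^*\cup ta^*$. They ensure that
$$c(ta^*)\le c(E^*\cup ta^*)=c(E^*\cup a^*)\le C, \tag{9}$$
and fewer than $k^*$ of these inequalities are tight.

*Schedule.* At level $s=0,1,\dots$, all *active* indices have $t_j=2^s$. At level $0$, all indices start active.

While there are $n\ge L^{13}k^*$ active indices, perform a round. Apply Lemma 8 to the lists $2^s\rho$, $2^s\rho^*$, $2^s\sigma$ on a set of at least $0.9n$ active indices where they are thin; such a set is found below. Replace $t_j$ by $(1+\theta_j)t_j$. The polyhedron is given by the constraints above together with $\sum\theta_j=0$, so it has depth at most $Ck^*$.

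Within the set $G$ of Lemma 8, indices with $\theta_j=-1$ disappear, those with $\theta_j=1$ pass to level $s+1$, and the at most $Ck^*$ others are set aside. When fewer than $L^{13}k^*$ active indices remain, set them aside too and go to the next level. Stop when a level is empty.

Each level has at most $CL$ rounds. Since $\sum\theta_j=0$, at most $60\%$ of its indices pass to the next level. Hence there are at most $CL$ levels and $CL^2$ rounds, and the final $t$ has at most $CL^{14}k^*$ nonzero coordinates.

*Invariants.* Let $T$ be the sum of all the vectors $t$ so far, including the initial and current ones. Let $\hat E=(\tau_le_l)$, where $\tau_{i(j)}=T_j$ for $j\in J$, and $\tau_l=1$ in the other rows. Subadditivity gives $c(\hat E)\le CL^{112}$, so $\hat E$ is a $k$-base. At level $s$, all $\tau_l\le CL^22^s$, and $\tau_{i(j)}\ge2^s$ for active $j$.

We shall show that the lists in each round are $CL^5\delta^6$-thin over the current $\hat E$. The function $h_{\hat E}$ only increases. Summing the errors in Lemma 8 therefore gives, for $y\in\{\rho,\rho^*,\sigma\}$,
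$$h_{ty}\le2h_y+\delta^5h_{\hat E},\qquad h_y\le2h_{ty}+\delta^5h_{\hat E}. \tag{10}$$

*Thinness.* Assume (10) at the start of a round. By Lemma 5, the active vectors $2^s\rho_j$ have a lift $r$ over $\hat E$ with row norms at most $31$. Then $r'_{lj}=2^{-s}\tau_lr_{lj}$ is a lift of the active $\rho_j$ over $E$, with row norms at most $CL^2$.

The difference $r'-r^0$ lifts the zero family. By Lemma 11(1), all but $Ck$ of its rows have norm less than $\delta^6$. The rows $i(j)$ are distinct and $r^0_{i(j),j}=0$. So for all but $Ck$ active $j$,
$$|r_{i(j),j}|\le|r'_{i(j),j}|<\delta^6. \tag{11}$$

Add $2^s\omega_j/\tau_{i(j)}$ to each entry $r_{i(j),j}$. This gives a lift $\tilde r$ over $\hat E$ of the active vectors $2^sa_j$. These vectors form a family of bounded mass, dominated by $Ch_{\hat E}$, and $\tilde r$ has bounded row norms. Apply Lemma 11 to $\tilde r$ with threshold $\delta^6$. When (11) holds, $|\tilde r_{i(j),j}|\ge\delta/(CL^2)$, so this entry is large.

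Exclude the columns that violate (11), those whose row $i(j)$ is a hub, and those with two large entries in ordinary rows. This excludes at most $n/50$ columns. In every remaining column, the only large entry of $\tilde r$ in an ordinary row is in row $i(j)$. On the remaining columns, each ordinary row of $r$ therefore has norm at most $(L^5+1)\delta^6$. The hub rows span a space of dimension at most $Cn/L^{10}$. Thus $2^s\rho$ is thin on these columns.

The same argument applies to $\rho^*$. On the common remaining columns it also gives thinness of $2^s\sigma$, because $|\omega_j/\omega_j^*|\le1$. This completes the induction.

*Conclusion.* Take the final $t$ and $T$, and put $A'=ta$ and $B'=Ta^*$. Use $e_{i(j)}=(a_j^*-\rho_j^*)/\omega_j^*$, and sum (10) for $\rho^*$ over all rounds. This gives
$$h_{\hat E}\le h_E+\delta^{-1}\big(h_{B'}+CL^2(h_E+\delta^5h_{\hat E})\big).$$
Absorbing the last term on the left, we obtain
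$$\delta^5h_{\hat E}\le\delta^3(h_{B'}+h_E). \tag{12}$$
We also have $h_a\le h_{a^*}+h_\sigma$ and $h_{t\sigma}\le h_{ta}+h_{ta^*}$. Together with (10) and (12), these prove (8).

The mass of $A'\cup B'$ is at most $CL^2$. By (10) for $\rho$ and $\rho^*$, we have $h_{A'\cup B'}\le CL^2h_{\hat E}$. So the cost is moderate by (2), which proves (i).

In case (ii), summing (9) over the rounds gives $c(B')\le CL^2$. By (10), (12) and $h_\sigma\le2h_R$,
$$h_{A'}\le h_{t\sigma}+h_{ta^*}\le4h_R+2h_{B'}+\delta^3h_E .$$
Thus (2) and (7) give $c(A')\le CL^2$. ∎

### Step 3: proof of Proposition 12

Apply Lemma 13(i) to the added vectors $\delta e_l$. It gives a family $E'$ of moderate cost with $\delta h_E\le8h_{E'}$. Apart from points of $B$, this family uses at most $CL^{14}k$ points. Therefore
$$E^*=B\cup c(E')^{-1}E'$$
satisfies the hypothesis of Lemma 13(ii) with $k^*=\lfloor L^{15}k\rfloor$.

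Partition $R$ into at most $L^{12}$ groups, each assigned to distinct rows. Apply Lemma 13(ii) to every group, and let $F$ be the union of the resulting families. Then $c(F)\le CL^{14}$, and by (7) and (8),
$$h_R\le4h_F+L^{12}\delta^3h_E\le4h_F+\tfrac12h_R .$$
Hence $h\le8L^8h_{F\cup P}$. The family $8L^8(F\cup P)$ has cost at most $CL^{22}\le L^{23}$. The number of points it uses is at most
$$d+k+L^{13}k+CL^{12}L^{14}k^*\le d+L^{42}k.\qquad∎$$

### Proof of Theorem 4(a)

Suppose that $1\le k\le C_1d$ and $\kappa(k)\le L^{110}$. Proposition 12 and Lemma 9 give
$$\kappa(k-1)\le CL^{84}\sqrt L\cdot L^{23}\le L^{110}.$$
Since $\kappa(C_1d)\le9$, downward induction yields $\kappa(0)\le L^{110}$. The completion of the corresponding family uses at most $2d$ points, contradicting (H). This proves Theorem 4(a), and with it Theorems 1 and 2. ∎
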